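\documentclass[11pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb,bm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\DeclareMathOperator{\curl}{curl}
\def\R{\mathbb{R}}
\def\p{\partial}
\def\eps{\varepsilon}
\def\wto{\rightharpoonup}
\def\ba{\mathbf{a}} \def\bb{\mathbf{b}} \def\be{\mathbf{e}}
\def\bff{\mathbf{f}} \def\bg{\mathbf{g}} \def\bh{\mathbf{h}}
\def\bp{\mathbf{p}} \def\bq{\mathbf{q}} \def\bu{\mathbf{u}}
\def\bv{\mathbf{v}} \def\bw{\mathbf{w}} \def\by{\mathbf{y}}
\def\bz{\mathbf{z}} \def\bF{\mathbf{F}} \def\bH{\mathbf{H}}
\def\bL{\mathbf{L}} \def\bU{\mathbf{U}} \def\bV{\mathbf{V}}
\def\bW{\mathbf{W}} \def\bX{\mathbf{X}} \def\bo{\mathbf{0}}
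\def\bal{\bm{\alpha}} \def\bbe{\bm{\beta}} \def\bze{\bm{\zeta}}
\def\bet{\bm{\eta}} \def\bnu{\bm{\nu}} \def\bpsi{\bm{\psi}}

\begin{document}

\title{Non-uniqueness of Leray--Hopf solutions to the Navier--Stokes equations driven by Dirichlet boundary data in $3D$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the three dimensional Navier--Stokes equations without body force in an arbitrary smooth bounded domain, with a time-dependent Dirichlet condition for the velocity. We construct boundary data, supported in a prescribed patch of the wall and smooth except at one point of space-time, that drive a fluid at rest to a continuum of different Leray--Hopf solutions. These solutions are smooth for positive times and satisfy the energy equality. More generally, every smooth flow loses uniqueness under a perturbation of its boundary values that is arbitrarily small in $L^s_tL^q_x$, whenever $1/s+1/q>1/2$. This is the whole supercritical range, and it contains the space $L^2$ of Dirichlet boundary controls. The proof rests on the construction of a linearly unstable, discretely self-similar potential flow in the half-space, and uses no computer assistance.
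\medskip

\noindent\textbf{Keywords}: Navier--Stokes equations, Leray--Hopf solutions, non-uniqueness, Dirichlet boundary control, Stokes drift.\\
\textbf{AMS Subject Classification}: 35Q30, 35A02, 76D03, 76D55.
\end{abstract}

\section{Introduction}

This paper concerns the incompressible Navier--Stokes system with no body force:
\begin{align}
\p_t\bv+\bv\cdot\nabla\bv-\Delta\bv+\nabla P&=\bo,\label{1}\\
\nabla\cdot\bv&=0,\label{2}
\end{align}
in $Q:=\Omega\times(0,T)$. Here $\Omega\subset\R^3$ is a bounded domain whose boundary $\Gamma$ is of class $C^\infty$, $T$ is finite, $\bv$ is the velocity, $P$ is the pressure, and the viscosity has been scaled to one. The fluid is set in motion through the wall:
\begin{align}
&\bv=\bh\qquad\text{on }\Sigma:=\Gamma\times(0,T),\label{3}\\
&\bv|_{t=0}=\bv_0\qquad\text{in }\Omega.\label{4}
\end{align}

Global weak solutions with an energy inequality go back to Leray \cite{Le} and Hopf \cite{Ho}. For time-dependent boundary values they are obtained by subtracting a lifting of $\bh$ (see, e.g., \cite{FKS,Ra}), and their uniqueness was left open. Uniqueness is known for very weak solutions in Serrin's class, which exist locally in time when $\bh$ belongs to suitable scaling invariant spaces \cite{Am,FGS}. The question matters for Dirichlet boundary control (cf.\ \cite{FGH}), since it asks whether the control $\bh$ determines the state $\bv$.

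A flow can be influenced through the body force, the initial velocity or the boundary values. For the first two inputs, Leray--Hopf solutions are now known to be non-unique. After an early example with a force in a time-varying domain \cite{La}, Jia and \v{S}ver\'ak \cite{JS} proposed to obtain non-uniqueness from the instability of a self-similar solution (see \cite{GS} for numerical evidence). Albritton, Bru\'e and Colombo \cite{ABC1} carried this out with zero initial velocity and a singular body force, and transferred their example to bounded domains with $\bh=\bo$ in \cite{ABC2}. Hou, Wang and Yang \cite{HWY} gave a computer-assisted proof for the unforced equations in $\R^3$ with a singular initial velocity. A cascade construction for the same problem is given in \cite{HQSZ}. The solutions obtained by convex integration in \cite{BV} are not known to belong to the Leray--Hopf class. We know of no example in which the force vanishes, the initial velocity is smooth, and uniqueness is destroyed from the wall alone. Our purpose is to provide one.

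We work under the following assumptions:
\begin{itemize}
\item[(A1)] $\bar\bv\in C^\infty(\overline\Omega\times[0,T])$ solves \eqref{1}--\eqref{4} with initial value $\bv_0$ and boundary value $\bar\bh$. The choice $\bar\bv=\bo$ is allowed.
\item[(A2)] $x_0$ is any point of $\Gamma$. Coordinates are chosen so that $x_0=0$ and the inner normal at $x_0$ is $\be_3$.
\end{itemize}
Our results are the following:
\begin{itemize}
\item[(1)] oscillating potential flows in the half-space can imitate the transport of vorticity by any compactly supported solenoidal field (see Proposition \ref{approx});
\item[(2)] there is a discretely self-similar potential flow in the half-space that is linearly unstable under perturbations vanishing on the wall (see Theorem \ref{unstable});
\item[(3)] after a change of $\bar\bh$ in an arbitrarily small neighbourhood of $(x_0,0)$, problem \eqref{1}--\eqref{4} has a continuum of Leray--Hopf solutions, all smooth for $t>0$ (see Theorem \ref{main}). The change can be made arbitrarily small in $L^s(0,T;\bL^q(\Gamma))$ whenever $1/s+1/q>1/2$ (see Corollary \ref{small}).
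\end{itemize}

Let us comment on the method and on its antecedents. Result (3) cannot be obtained by restricting the whole-space examples to a subdomain, because there is no reason for two of those solutions to have the same trace on its boundary. We follow the instability scenario of \cite{JS,ABC1}. Without a force, however, the background has to solve the equations. We therefore use gradients of harmonic functions, which solve \eqref{1}--\eqref{2} for any time dependence and are familiar from Coron's return method \cite{Co}. They carry no vorticity, so the unstable vortex of \cite{ABC1} must be replaced by another mechanism.

The vorticity of a small perturbation of a potential flow obeys the induction equation of dynamo theory. If the potential flow oscillates rapidly, this vorticity is transported on average by the Stokes drift, which is a Lie bracket. This is the effect described by Craik and Leibovich \cite{CL}; see \cite{Vl} for the bracket formula and the link with dynamos, and \cite{KJ} for the analogous averaging in ordinary differential equations. We justify the averaging in operator norm under the no-slip condition. An argument with harmonic exponentials in the manner of Calder\'on \cite{Ca} (see also \cite{CF}) shows that the drift is essentially arbitrary. Harmonic gradients also play a role in the recent preprints \cite{C1,C2} on global controllability. We then choose the drift so as to produce a dynamo, using two small rotating balls as in Herzenberg \cite{He} and alternating fast motion with rest as in Backus \cite{Ba}.

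The datum that we construct has a normal component, so it describes suction and blowing with zero net flux. It is unbounded near the single point $(x_0,0)$. We make no claim about purely tangential data or about data that are smooth everywhere.

Section 2 fixes the notation and introduces the linear problem in the half-space. Sections 3 and 4 contain results (1) and (2). Section 5 passes to the nonlinear problem in $\Omega$. Two routine energy estimates are proved in the Appendix.

\section{Preliminaries}

\subsection{Function spaces and weak solutions}

For a domain $D\subset\R^3$, let $\mathcal V(D)$ be the space of solenoidal fields in $C_c^\infty(D;\R^3)$, and let $\bH(D)$ and $\bV(D)$ be its closures in $\bL^2$ and $\bH^1$. Their elements are always extended by zero, and $(\cdot,\cdot)$ and $\|\cdot\|$ denote the inner product and the norm of $\bL^2$. For $D=\R^3_+=\{x_3>0\}$ we write $\mathcal V_+$, $\bH_+$, $\bV_+$. We recall (see \cite{So} for the standard facts on these spaces and on the Stokes operator) that
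$$
\bH_+=\{\bw\in\bL^2(\R^3):\ \nabla\cdot\bw=0\text{ in }\R^3,\ \bw=\bo\text{ for }x_3<0\},\qquad \bV_+=\bH_+\cap\bH^1(\R^3).
$$

Let $A$ be the Stokes operator in $\bH_+$ and $\bX:=D(A^3)\subset\bH^6(\R^3_+)$. Then
$$\mathcal V_+\subset\bX\subset\bV_+\subset\bH_+\subset\bV_+'\subset\bX'.$$
For $t>0$, $e^{-tA}$ extends to an injective operator in $\mathcal L(\bX',\bX)$, which is norm continuous in $t$. Every field in its range is real analytic in $\R^3_+$. Indeed, the vorticity of a Stokes flow $\bw$ solves the heat equation, and $-\Delta\bw=\curl\curl\bw$.

We shall use the Lie bracket and the dilations
$$[\bb,\bze]:=\bb\cdot\nabla\bze-\bze\cdot\nabla\bb,\qquad (R_\lambda\bw)(x):=\lambda\bw(\lambda x).$$
The bracket of two solenoidal fields is solenoidal, and $\|R_\lambda\bw\|=\lambda^{-1/2}\|\bw\|$.

Let $\mathcal X$ be the space of solenoidal fields $\bg$ on $Q$ such that
$$
\bg\in C([0,T];\bL^2(\Omega))\cap L^2(0,T;\bH^1(\Omega))\cap L^\infty(0,T;\bL^3(\Omega)),\qquad \p_t\bg\in L^2(0,T;\bV(\Omega)').
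$$

\begin{definition}[Leray--Hopf solutions]\label{LH}
Let $\bh$ be the trace of a lifting $\bg\in\mathcal X$. A distributional solution $\bv$ of \eqref{1}--\eqref{2} is a Leray--Hopf solution of \eqref{1}--\eqref{4} if $\by:=\bv-\bg\in C_w([0,T];\bH(\Omega))\cap L^2(0,T;\bV(\Omega))$, $\bv(0)=\bv_0$, and
\begin{equation}\label{EI}
\frac12\|\by(t)\|^2+\int_s^t\|\nabla\by\|^2\le\frac12\|\by(s)\|^2+\int_s^t\big[(\bv\cdot\nabla\by,\bg)-(\nabla\bg,\nabla\by)-\langle\p_t\bg,\by\rangle\big]
\end{equation}
for $s=0$, for almost every $s>0$, and for all $t\in[s,T]$.
\end{definition}

\begin{remark}\label{equality}
Our solutions will themselves belong to $\mathcal X$. Then $\p_t\by\in L^2(0,T;\bV(\Omega)')$ and $\bv\otimes\bv\in\bL^2(Q)$, so the equation can be tested by $\by$. Hence \eqref{EI} holds with equality, for all $s<t$ and for every choice of the lifting.
\end{remark}

\begin{lemma}\label{compact}
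Let $I$ be a bounded interval and let $\bW_n$ be bounded in $L^\infty(I;\bL^2(\R^3))\cap L^2(I;\bH^1(\R^3))$. If $\bW_n(t)\wto\bW(t)$ in $\bL^2$ for every $t$, then
$$\int_I\int_{\R^3}(1+|x|)^{-1}|\bW_n-\bW|^2\,dx\,dt\to0.$$
\end{lemma}
\begin{proof}
The space $\bH^1(\R^3)$ embeds compactly in the weighted space. Thus, for each $\kappa>0$, there are finitely many $\bff_j\in\bL^2$ such that
$\int(1+|x|)^{-1}|\bw|^2\le\sum_j(\bw,\bff_j)^2+\kappa\|\bw\|_{\bH^1}^2$ for all $\bw\in\bH^1$. Apply this to $\bW_n(t)-\bW(t)$ and use dominated convergence.
\end{proof}

\subsection{The linear problem in the half-space}

A \emph{drift} on $[0,\tau]$ is a measurable solenoidal field $\bb(x,t)$ on $\R^3_+\times[0,\tau]$ with $|\bb|+|\nabla\bb|\le C(1+|x|)^{-1}$. No boundary condition is imposed on $\bb$. We associate with it the problem
\begin{equation}\label{lin}
\p_t\bw-\Delta\bw+\curl\bw\times\bb+\nabla\pi=\bo,\quad\nabla\cdot\bw=0\quad\text{in }\R^3_+,\qquad\bw|_{x_3=0}=\bo.
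\end{equation}
If $\curl\bb=\bo$, then
\begin{equation}\label{potid}
\bb\cdot\nabla\bw+\bw\cdot\nabla\bb=\curl\bw\times\bb+\nabla(\bb\cdot\bw),
\end{equation}
and \eqref{lin} is the linearization of \eqref{1} at $\bb$. For every drift and all $\bw,\bze\in\bV_+$ we have
\begin{equation}\label{dual}
(\curl\bw\times\bb,\bze)=(\bw,\curl(\bb\times\bze))=-(\bw,[\bb,\bze]).
\end{equation}
The weak form of \eqref{lin} and its energy identity therefore read
\begin{align}
\frac{d}{dt}(\bw,\bze)+(\nabla\bw,\nabla\bze)&=(\bw,\p_t\bze+[\bb,\bze]),\label{weak}\\
\frac12\frac{d}{dt}\|\bw\|^2+\|\nabla\bw\|^2&=-(\bw\cdot\nabla\bb,\bw),\label{energy}
\end{align}
where $\bze\in L^2(0,\tau;\bV_+)\cap H^1(0,\tau;\bH_+)$.

\begin{lemma}[Well-posedness and dependence on the drift]\label{wp}
For $\bw(0)\in\bH_+$, problem \eqref{lin} has a unique solution in $L^\infty(0,\tau;\bH_+)\cap L^2(0,\tau;\bV_+)$. It is continuous in $\bH_+$ and satisfies \eqref{energy}. If $\bw(0)\in\bV_+$, then $\bw\in L^2(0,\tau;D(A))\cap H^1(0,\tau;\bH_+)$. The operator $M_\bb(\tau):\bw(0)\mapsto\bw(\tau)$ has the following properties:
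\begin{itemize}
\item[(i)] $\|M_\bb(\tau)-M_{\bb'}(\tau)\|_{\mathcal L(\bH_+)}\le C\|\bb-\bb'\|_{L^4(0,\tau;\bL^6)}$, where $C$ depends only on a bound for $\bb$ and $\bb'$ in $L^4(0,\tau;\bL^6)$;
\item[(ii)] $M_\bb(\tau)-e^{-\tau A}$ is compact on $\bH_+$.
\end{itemize}
\end{lemma}

The proof is given in the Appendix.

\section{Approximation by Potential Flows}

For $\xi\in\R^2\setminus\{0\}$ set $\bnu(\xi):=(i\xi,-|\xi|)\in\mathbb C^3$. Dot products of complex vectors are bilinear. Let $\mathcal P$ be the real vector space of the fields $\nabla\varphi$ with
\begin{equation}\label{packet}
\varphi(x)=\int_{\R^2}e^{\bnu(\xi)\cdot x}m(\xi)\,d\xi,\qquad m\in C_c^\infty(\R^2\setminus\{0\}),\quad m(-\xi)=\overline{m(\xi)}.
\end{equation}
The function $\varphi$ is harmonic in $\R^3$. On $\{x_3\ge-1\}$ it decays faster than any power of $|x|$, together with all its derivatives. Moreover, $\nabla\varphi=\curl\bpsi$ for a real field with the same decay, namely
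$$\bpsi(x)=\int_{\R^2} i|\xi|^{-1}(-\xi_2,\xi_1,0)\,e^{\bnu(\xi)\cdot x}m(\xi)\,d\xi.$$
The space $\mathcal P$ is invariant under dilations.

\begin{definition}
A \emph{potential control} on a compact interval $I$ is a finite sum $\ba(x,t)=\sum_jc_j(t)\bp_j(x)$, where $\bp_j\in\mathcal P$ and the $c_j$ are smooth functions supported in the interior of $I$.
\end{definition}

A potential control $\ba=\nabla\varphi$ solves \eqref{1}--\eqref{2} with pressure $-\p_t\varphi-\frac12|\ba|^2$. This section is devoted to the following statement.

\begin{proposition}[Approximation of arbitrary drifts]\label{approx}
For all $\bu\in\mathcal V_+$ and $\tau>0$ there are potential controls $\ba_n$ on $[0,\tau]$ such that $M_{\ba_n}(\tau)\to M_\bu(\tau)$ in the norm of $\mathcal L(\bV_+,\bV_+')$.
\end{proposition}

\subsection{Density of the Stokes drifts}

Let $\mathcal D$ be the linear span of $\{[\bp,\bq]:\bp,\bq\in\mathcal P\}$.

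\begin{lemma}\label{density}
The closure of $\mathcal D$ in $\bL^6(\R^3_+)$ contains $\mathcal V_+$.
\end{lemma}
\begin{proof}
Let $\bff\in\bL^{6/5}(\R^3_+)$ annihilate $\mathcal D$. By the Hahn--Banach theorem, it suffices to show that $\bff$ annihilates $\mathcal V_+$. Write $x=(x',x_3)$ and set
$$\widehat\bff(k,x_3):=\int_{\R^2}\bff(x)e^{ik\cdot x'}dx',\qquad \bF(k,z):=\int_0^\infty\widehat\bff(k,x_3)e^{-zx_3}dx_3.$$
By the Hausdorff--Young and Minkowski inequalities, the function $k\mapsto\|\widehat\bff(k,\cdot)\|_{L^{6/5}}$ belongs to $L^6(\R^2)$, with norm at most $C\|\bff\|_{\bL^{6/5}}$. In particular, $\bF(k,\cdot)$ is holomorphic in $\{\operatorname{Re}z>0\}$ for almost every $k$.

For $\bnu=\bnu(\xi)$ and $\bnu'=\bnu(\xi')$ we have
$$\big[\bnu e^{\bnu\cdot x},\bnu'e^{\bnu'\cdot x}\big]=(|\xi||\xi'|-\xi\cdot\xi')\,(\bnu'-\bnu)\,e^{(\bnu+\bnu')\cdot x}.$$
The complex span of $\mathcal P$ corresponds to arbitrary $m\in C_c^\infty(\R^2\setminus\{0\};\mathbb C)$ in \eqref{packet}. Hence, for all such $m,m'$,
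$$\iint m(\xi)m'(\xi')\,(|\xi||\xi'|-\xi\cdot\xi')\,(\bnu'-\bnu)\cdot\bF(\xi+\xi',|\xi|+|\xi'|)\,d\xi\,d\xi'=0.$$
(The left-hand side equals the pairing of $\bff$ with the bracket when $\bff\in C_c^\infty$, and both expressions are continuous in $\bff\in\bL^{6/5}$.) The factor $|\xi||\xi'|-\xi\cdot\xi'$ is positive almost everywhere. By Fubini's theorem and continuity in $\xi$, we obtain
\begin{equation}\label{orth}
\big(\bnu(k-\xi)-\bnu(\xi)\big)\cdot\bF(k,|\xi|+|k-\xi|)=0
\end{equation}
for almost every $k\neq0$ and all $\xi\notin\{0,k\}$.

Fix such a $k$ and a real $z>|k|$, and let $\xi$ run over the ellipse $|\xi|+|k-\xi|=z$. Each vector $\bnu(k-\xi)-\bnu(\xi)$ has zero dot product with $\bnu(k-\xi)+\bnu(\xi)=(ik,-z)$, because $\bnu\cdot\bnu=0$. Their horizontal parts $i(k-2\xi)$ span $\mathbb C^2$. So these vectors span the whole plane annihilated by $(ik,-z)$, and \eqref{orth} gives
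$$(ik,-z)\times\bF(k,z)=\bo.$$
By analytic continuation this holds for $\operatorname{Re}z>0$. On the line $\operatorname{Re}z=1$ it says that the Fourier transform of $e^{-x_3}\curl\bff$ vanishes, where $\bff$ is extended by zero. Thus $\bff$ is a gradient in $\R^3$ and annihilates $\mathcal V_+$.
\end{proof}

\subsection{Averaging in operator norm}

Let $\bu=\sum_{j=1}^n[\bp_j,\bq_j]\in\mathcal D$. We introduce the $2\pi$-periodic fields
$$\bbe(x,\theta):=\sum_{j=1}^n\sqrt{2/j}\,\big(\bp_j(x)\sin j\theta-\bq_j(x)\cos j\theta\big),\qquad\bal:=\p_\theta\bbe,$$
and the irrotational drift $\bb_\eps(x,t):=\eps^{-1}\bal(x,t/\eps^2)$. If $\langle\cdot\rangle$ denotes the mean in $\theta$, then $\langle[\bbe,\bal]\rangle=2\bu$.

\begin{lemma}\label{aver}
As $\eps\to0$, $M_{\bb_\eps}(\tau)\to M_\bu(\tau)$ in $\mathcal L(\bV_+,\bV_+')$.
\end{lemma}
\begin{proof}
Let $\bw=\bw_\eps$ solve \eqref{lin} with drift $\bb_\eps$ and $\|\bw_\eps(0)\|_{\bV_+}\le1$. Functions of $\theta$ are evaluated at $\theta=t/\eps^2$.

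\textit{Step 1. Uniform estimates}. The matrix $S:=\nabla\bbe$ is bounded and symmetric, and $\nabla\bb_\eps=\eps\,\p_tS$. Hence \eqref{energy} becomes
$$\frac{d}{dt}\Big(\frac12\|\bw\|^2+\eps(S\bw,\bw)\Big)+\|\nabla\bw\|^2=2\eps(S\bw,\p_t\bw).$$
Testing \eqref{lin} by $\p_t\bw$ gives
$$\frac{d}{dt}\|\nabla\bw\|^2+\|\p_t\bw\|^2\le\|\curl\bw\times\bb_\eps\|^2\le C_0\eps^{-2}\|\nabla\bw\|^2.$$
We multiply the second relation by $\eps^2/(2C_0)$ and add it to the first. For small $\eps$, the inequalities of Young and Gronwall yield
\begin{equation}\label{unif}
\sup_{[0,\tau]}\|\bw_\eps\|^2+\int_0^\tau\big(\|\nabla\bw_\eps\|^2+\eps^2\|\p_t\bw_\eps\|^2\big)\,dt\le C.
\end{equation}

\textit{Step 2. Weak convergence}. Suppose that $\bw_\eps(0)\wto\bw^0$ in $\bV_+$, and let $\bze\in\mathcal V_+$. The sum $[\bal,[\bbe,\bze]]+[\bbe,[\bal,\bze]]=\p_\theta[\bbe,[\bbe,\bze]]$ has mean zero. By the Jacobi identity, the difference of the same two terms is $[[\bal,\bbe],\bze]$. Therefore
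$$\langle[\bal,[\bbe,\bze]]\rangle=-[\bu,\bze],$$
and there is a periodic $\bze_2(\cdot,\theta)\in\mathcal V_+$, supported in $\operatorname{supp}\bze$, with $\p_\theta\bze_2=[\bal,[\bbe,\bze]]+[\bu,\bze]$. The field $\bze_\eps:=\bze-\eps[\bbe,\bze]+\eps^2\bze_2$ takes its values in $\mathcal V_+$ and satisfies
$$\p_t\bze_\eps+[\bb_\eps,\bze_\eps]=[\bu,\bze]+\eps[\bal,\bze_2].$$
Inserting it in \eqref{weak} and using \eqref{unif}, we find, uniformly in $t$,
$$(\bw_\eps(t),\bze)=(\bw_\eps(0),\bze)+\int_0^t(\bw_\eps,\Delta\bze+[\bu,\bze])\,ds+O(\eps).$$
Every weak limit point of $\bw_\eps$ thus solves \eqref{lin} with drift $\bu$ and datum $\bw^0$. By uniqueness and the same identity, $\bw_\eps(\tau)\wto M_\bu(\tau)\bw^0$ in $\bH_+$. Consequently,
\begin{equation}\label{step2}
\big(M_{\bb_\eps}(\tau)-M_\bu(\tau)\big)\bw_\eps(0)\wto\bo\quad\text{in }\bH_+.
\end{equation}

\textit{Step 3. Weakly null test functions}. Let $\bze^\eps\wto\bo$ in $\bV_+$ and $\by(t):=e^{-(\tau-t)A}\bze^\eps$. Then $\by$ is bounded in $C([0,\tau];\bV_+)\cap H^1(0,\tau;\bH_+)$. For each $t<\tau$, $\by(t)\wto\bo$ in $\bH^2(\R^3_+)$, so $\by(t)\to\bo$ in $\bH^1$ on bounded sets. Since $\bbe$ and $\bu$ decay at infinity, dominated convergence gives
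\begin{equation}\label{null}
[\bbe,\by]\to\bo,\quad[\bu,\by]\to\bo\qquad\text{in }L^2(0,\tau;\bL^2).
\end{equation}
Using $\by$ as a test function in \eqref{weak} for both drifts, we get
$$\big((M_{\bb_\eps}(\tau)-M_\bu(\tau))\bw_\eps(0),\bze^\eps\big)=\int_0^\tau(\bw_\eps,[\bb_\eps,\by])\,dt-\int_0^\tau(M_\bu(t)\bw_\eps(0),[\bu,\by])\,dt.$$
The last integral tends to zero by \eqref{null}. In the first one we write $\bb_\eps=\eps\,\p_t\bbe$ and integrate by parts in time. In view of \eqref{dual}, it equals
$$\eps(\bw_\eps,[\bbe,\by])\Big|_0^\tau-\int_0^\tau(\eps\p_t\bw_\eps,[\bbe,\by])\,dt+\eps\int_0^\tau(\curl\bw_\eps\times\bbe,\p_t\by)\,dt,$$
which tends to zero by \eqref{unif} and \eqref{null}.

Along a subsequence, any bounded sequence in $\bV_+$ is the sum of a fixed element and a weakly null sequence. Hence \eqref{step2} and Step 3 give the convergence in norm.
\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
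By Lemma \ref{density} and Lemma \ref{wp}(i), it suffices to treat $\bu\in\mathcal D$. We apply Lemma \ref{aver}, and then cut off $\bb_\eps$ near $t=0$ and $t=\tau$. By Lemma \ref{wp}(i), this changes $M_{\bb_\eps}(\tau)$ as little as we wish.
\end{proof}

\section{An Unstable Potential Flow}

Let $\mathcal M$ be the set of all limits in $\mathcal L(\bX,\bX')$ of sequences $M_{\ba_n}(\tau_n)$, where $\tau_n\to0$ and $\ba_n$ is a potential control on $[0,\tau_n]$. The set $\mathcal M$ is closed.

\subsection{Fast transport and small rotors}

\begin{lemma}\label{fast}
Let $\Phi$ be the time-one map of the flow of $\bu\in\mathcal V_+$, and let $\Phi^*\bze:=(D\Phi)^{-1}\,\bze\circ\Phi$. The operator $T_\Phi$ defined by $\langle T_\Phi\bw,\bze\rangle:=(\bw,\Phi^*\bze)$ belongs to $\mathcal M$.
\end{lemma}
\begin{proof}
Let $\Phi_s$ be the flow of $\bu$, and let $\bw(t)$ solve \eqref{lin} on $[0,\tau]$ with drift $\bu/\tau$. By \eqref{energy}, $\int_0^\tau\|\nabla\bw\|^2dt\le C\|\bw(0)\|^2$ with $C$ independent of $\tau$. For $\bze\in\mathcal V_+$, the field $\Phi_{1-t/\tau}^*\bze\in\mathcal V_+$ is annihilated by $\p_t+[\bu/\tau,\cdot\,]$, and its norm in $\bV_+$ is at most $C\|\bze\|_{\bV_+}$. Hence \eqref{weak} gives
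$$|(\bw(\tau),\bze)-(\bw(0),\Phi^*\bze)|\le C\sqrt\tau\,\|\bw(0)\|\,\|\bze\|_{\bV_+}.$$
So $M_{\bu/\tau}(\tau)\to T_\Phi$ in $\mathcal L(\bV_+,\bV_+')$ as $\tau\to0$, and Proposition \ref{approx} applies.
\end{proof}

For $\sigma=(x,\be)\in\R^3_+\times\mathbb S^2$, define $Z_\sigma,Y_\sigma\in\mathcal L(\bX,\R^2)$ by
$$Z_\sigma\bw:=\big(\be\cdot\curl\bw,\ \p_\be(\be\cdot\curl\bw)\big)(x),\qquad Y_\sigma\bze:=\big(\p_\be(\be\cdot\bze),\ -\be\cdot\bze\big)(x).$$

\begin{lemma}[Rotors]\label{rotor}
For every $\sigma$ and every $c\in\R$, we have $I+c\,Y_\sigma^*Z_\sigma\in\mathcal M$.
\end{lemma}
\begin{proof}
We use coordinates $y=r\omega$, $|\omega|=1$, centered at $x$, and denote by $O_\vartheta$ the rotation through the angle $\vartheta$ about $\be$. Choose $\chi\in C_c^\infty(0,1)$ with $-\frac{4\pi}{3}\int_0^1\chi(r)r^4dr=c$. For small $\ell>0$ put $\Theta(r):=\ell^{-5}\chi(r/\ell)$. The field $\Theta(|y|)\,\be\times y$ belongs to $\mathcal V_+$, and its time-one map is $\Phi(y)=O_{\Theta(|y|)}y$. We shall prove that $T_\Phi\to I+cY_\sigma^*Z_\sigma$ as $\ell\to0$.

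Let $\bw,\bze$ lie in the unit ball of $\bX$, so that they are bounded in $C^3$. All error terms below are uniform in $\bw$ and $\bze$. Since $\nabla\Theta\perp\be\times y$, we have $(D\Phi)^{-1}=(I-(\be\times y)\otimes\nabla\Theta)O_\Theta^{-1}$. With
$$F(r,\omega):=\bw(r\omega)\cdot(\be\times r\omega),\qquad G(r,\omega):=\omega\cdot\bze(r\omega),$$
this gives
\begin{equation}\label{rot1}
(\bw,\Phi^*\bze)-(\bw,\bze)=-\int_0^\ell\int_{\mathbb S^2}r^2F(r,\omega)\,\Theta'(r)\,G(r,O_{\Theta(r)}\omega)\,d\omega\,dr+O(\ell^3).
\end{equation}

Let a bar denote the average over the rotations $O_\vartheta$, and set
$$G_1(r,\omega):=\frac1{2\pi}\int_0^{2\pi}\vartheta\,G(r,O_\vartheta\omega)\,d\vartheta.$$
Then $G_1$ and $\p_rG_1$ are bounded, and
$$\Theta'(r)\,(G-\overline G)(r,O_{\Theta(r)}\omega)=\frac{d}{dr}\big[G_1(r,O_{\Theta(r)}\omega)\big]-(\p_rG_1)(r,O_{\Theta(r)}\omega).$$
As $|F|\le Cr$ and $|\p_r(r^2F)|\le Cr^2$, an integration by parts in $r$ shows that $G-\overline G$ contributes $O(\ell^3)$ to \eqref{rot1}. Since $\int_{\mathbb S^2}F\overline G=\int_{\mathbb S^2}\overline FG$, we are left with
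\begin{equation}\label{rot2}
(\bw,\Phi^*\bze)-(\bw,\bze)=-\int_0^\ell\Theta'(r)\Big(\int_{|y|=r}\overline F\,\bze\cdot\omega\,dS\Big)dr+O(\ell^3).
\end{equation}

Write $B:=\be\cdot\curl\bw$ and $y=y_\perp+y_\be\be$ with $y_\perp\perp\be$. The number $2\pi\overline F$ is the circulation of $\bw$ along the circle $\{O_\vartheta y\}$. By Stokes' theorem,
$$\overline F=F_0+O(|y|^4),\qquad F_0(y):=\tfrac12|y_\perp|^2\big(B(0)+y_\be\,\p_\be B(0)\big).$$
We now use $\nabla\cdot\bze=0$ twice, first in the divergence theorem and then in the form $\nabla_\perp\cdot\bze_\perp=-\p_\be(\be\cdot\bze)$. As $\int_{|y|<r}y_iy_j\,dy=\frac{4\pi}{15}r^5\delta_{ij}$, we get
\begin{align*}
\int_{|y|=r}\overline F\,\bze\cdot\omega\,dS&=\int_{|y|<r}\bze\cdot\nabla F_0\,dy+O(r^6)\\
&=\frac{4\pi}{15}r^5\big(-B\,\p_\be(\be\cdot\bze)+(\be\cdot\bze)\,\p_\be B\big)(0)+O(r^6)\\
&=-\frac{4\pi}{15}r^5\,Z_\sigma\bw\cdot Y_\sigma\bze+O(r^6).
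\end{align*}
Finally, $\frac{4\pi}{15}\int\Theta'r^5dr=c$ and $\int|\Theta'|r^6dr=O(\ell)$. The right-hand side of \eqref{rot2} is therefore $c\,Z_\sigma\bw\cdot Y_\sigma\bze+O(\ell)$. Lemma \ref{fast} and the closedness of $\mathcal M$ give the assertion.
\end{proof}

Set $E:=e^{-A}$. The next lemma says that two rotors can be placed so that each detects the field produced by the other.

\begin{lemma}\label{generic}
There are $\sigma_1,\sigma_2$ for which the $2\times2$ matrices
$$N_1:=Z_{\sigma_2}EY_{\sigma_1}^*,\qquad N_2:=Z_{\sigma_1}ER_2EY_{\sigma_2}^*$$
are both invertible.
\end{lemma}
\begin{proof}
Let $\mathcal K\in\mathcal L(\bX',\bX)$ be either $E$ or $ER_2E$, and let $d(\sigma,\sigma'):=\det(Z_\sigma\mathcal KY_{\sigma'}^*)$. It suffices to show that $\{d\ne0\}$ is open and dense. The function $d$ is continuous. It is real analytic in each of $\sigma$ and $\sigma'$ separately, because the ranges of $\mathcal K$ and $\mathcal K^*$ consist of analytic fields. If $d$ vanished on an open set, it would thus vanish identically. We exclude this.

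Take $\sigma'$ with direction $\be_3$, and let $\bw^1,\bw^2$ be the images under $\mathcal KY_{\sigma'}^*$ of the basis vectors of $\R^2$. They are linearly independent, since $\mathcal K$ is injective and the two components of $Y_{\sigma'}$ are independent on $\mathcal V_+$. Their vorticities are independent too, since $\|\curl\bw\|=\|\nabla\bw\|$ on $\bV_+$.

The functional $Y_{\sigma'}$ is invariant under all rotations and reflections that fix a certain vertical line pointwise. The operator $E$ commutes with these isometries, and $R_2$ only moves the line. Hence $\bw^1$ and $\bw^2$ are axisymmetric without swirl about a common axis, and $\curl\bw^i=f_i\be_\vartheta$, where $\be_\vartheta$ is the azimuthal unit vector. For $\sigma=(x,\be)$ with $x$ off the axis,
$$d(\sigma,\sigma')=(\be\cdot\be_\vartheta)^2\,(f_1\p_\be f_2-f_2\p_\be f_1)(x).$$
If this vanished for all $\sigma$, then $f_2/f_1$ would be constant on some ball. By analyticity the two vorticities would be linearly dependent, a contradiction.
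\end{proof}

\subsection{Instability and spectral splitting}

\begin{theorem}[Linear instability]\label{unstable}
There is a potential control $\ba^0$ on $[0,3]$ such that $K_0:=R_2M_{\ba^0}(3)\in\mathcal L(\bH_+)$ has spectral radius larger than $2$. Its spectrum in $\{|\mu|\ge1\}$ consists of finitely many eigenvalues of finite algebraic multiplicity.
\end{theorem}
\begin{proof}
With $\sigma_1,\sigma_2$ from Lemma \ref{generic}, consider
$$K^{(c)}:=R_2E\,(I+cY_{\sigma_2}^*Z_{\sigma_2})\,E\,(I+cY_{\sigma_1}^*Z_{\sigma_1})\,E\in\mathcal L(\bH_+).$$
By Lemma \ref{rotor}, $K^{(c)}$ is the norm limit of operators
$$R_2\,e^{-(1-\tau_n-\tau_n')A}\,M_{\ba_n'}(\tau_n')\,E\,M_{\ba_n}(\tau_n)\,E.$$
Each of these equals $R_2M_\ba(3)$, where the potential control $\ba$ is obtained by joining $\ba_n$, $\ba_n'$ and three intervals of rest.

As $c\to\infty$, $c^{-2}K^{(c)}$ converges in norm to the finite rank operator
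$$K_\infty:=(R_2EY_{\sigma_2}^*N_1)(Z_{\sigma_1}E).$$
Its nonzero eigenvalues are those of the product in reverse order, which is the invertible matrix $N_2N_1$. Let $\mu_0\ne0$ be one of them. Since $\mu_0$ is isolated, every operator in some neighbourhood of $K_\infty$ has spectrum in $\{|\mu-\mu_0|<|\mu_0|/2\}$ (see \cite[Chapter IV, \S3]{Ka}). We choose $c$ with $c^2|\mu_0|>4$, and then $\ba^0$, so that $c^{-2}K_0$ lies in this neighbourhood. This proves the first assertion.

By Lemma \ref{wp}(ii), $K_0$ is a compact perturbation of $R_2e^{-3A}$, whose norm is at most $2^{-1/2}$. The second assertion follows from the analytic Fredholm theorem.
\end{proof}

\begin{corollary}\label{gap}
There exist numbers $L\ge2$ and $\rho\in(L^{1/2},L)$ and a potential control $\ba$ on $[1,L^2]$ with the following property. Let $K\bw(1):=R_L\bw(L^2)$, where $\bw$ solves \eqref{lin} with drift $\ba$. Then $K$ commutes with a projection $\Pi$ of $\bH_+$ onto a finite dimensional space $\mathcal E\neq\{\bo\}$, and
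\begin{equation}\label{split}
3\|K(I-\Pi)\|+6<\rho,\qquad\|(K|_{\mathcal E})^{-1}\|\le\frac1{2\rho}.
\end{equation}
\end{corollary}
\begin{proof}
Choose $r\in(3/2,2)$ such that $K_0$ has no spectrum on $\{|\mu|=r\}$. The Riesz projection $\Pi$ associated with $\{|\mu|>r\}$ is real, nonzero and of finite rank. By the spectral radius formula, $K=K_0^m$ and $\rho=r^m$ satisfy \eqref{split} for large $m$.

Put $L:=2^m$. We translate $\ba^0$ in time to the interval $[1,4]$ and set
$$\ba(y,s):=2^{-j}\ba^0(2^{-j}y,4^{-j}s)\qquad\text{for }4^j\le s\le4^{j+1},\quad 0\le j<m.$$
If $\bw$ solves \eqref{lin} with drift $\ba$, then $2^j\bw(2^jy,4^js)$ solves it on $[1,4]$ with drift $\ba^0$. Hence $R_L\bw(L^2)=K_0^m\bw(1)$.
\end{proof}

\section{Non-uniqueness in a Bounded Domain}

We can now state the main result.

\begin{theorem}[Non-uniqueness]\label{main}
Assume (A1)--(A2) and let $\delta>0$. There is a solenoidal field $\bU$ on $\overline\Omega\times[0,T]$ with the following properties.
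\begin{itemize}
\item[(i)] $\bU$ is smooth except at $(x_0,0)$, and vanishes if $t=0$, if $t\ge\delta$ or if $|x-x_0|\ge\delta$. For all $i,j,N\geq0$,
\begin{equation}\label{Ubound}
|\nabla^i\p_t^j\bU(x,t)|\le C_{i,j,N}\,t^{-\frac{1+i}2-j}\Big(1+\frac{|x-x_0|}{\sqrt t}\Big)^{-N},
\end{equation}
with constants independent of $\delta$.
\item[(ii)] Problem \eqref{1}--\eqref{4} with initial value $\bv_0$ and boundary value $\bh:=\bar\bh+\bU|_\Sigma$ has a continuum of distinct Leray--Hopf solutions. They are smooth on $\overline\Omega\times(0,T]$, satisfy \eqref{EI} with equality, and have the form $\bv=\bar\bv+\bU+\bw$, where
$$\bw(0)=\bo,\qquad\|\bw\|_{C([0,T];\bV(\Omega))}+\|\bw\|_{L^2(0,T;\bH^2(\Omega))}\le\delta.$$
\end{itemize}
\end{theorem}

Throughout this section $L,\rho,\ba,K,\Pi,\mathcal E$ are those of Corollary \ref{gap}, and
$$\Omega_k:=L^k\Omega,\qquad t_k:=L^{-2k},\qquad\eps_k:=\rho^{-k}.$$
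The index $k$ is always large, and constants do not depend on it.

\subsection{The lifting function and the rescaled problem}

By (A2), near the origin $\Omega$ is the region above the graph of a function of size $O(|x'|^2)$. Hence every compact subset of $\{y_3>0\}$ is contained in $\Omega_k$ for large $k$, and every compact subset of $\{y_3<0\}$ is disjoint from $\Omega_k$ for large $k$. Moreover,
\begin{equation}\label{flat}
\overline\Omega_k\cap\{|y|\le2L^{k/4}\}\subset\{y_3\ge-1\}.
\end{equation}
Write $\ba=\nabla\varphi=\curl\bpsi$ as in Section 3. Fix $\chi\in C_c^\infty(\{|y|<2\})$ with $\chi=1$ for $|y|\le1$, and put
$$\chi_k(y):=\chi(L^{-k/4}y),\qquad\ba_k:=\curl(\chi_k\bpsi).$$
Then $\ba_k=\ba$ for $|y|\le L^{k/4}$. By \eqref{flat}, every derivative of $\ba_k$ is $O((1+|y|)^{-N})$ on $\overline\Omega_k\times[1,L^2]$ for every $N$, uniformly in $k$.

Given a large integer $k_0$, we define
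\begin{equation}\label{Udef}
\bU(x,t):=L^k\ba_k(L^kx,L^{2k}t)\qquad\text{for }t_k\le t\le t_{k-1},\quad k>k_0,
\end{equation}
and $\bU:=\bo$ for $t=0$ and for $t\ge t_{k_0}$. This field vanishes near each time $t_k$, and on $[t_k,t_{k-1}]$ it is supported in $\{|x|\le2L^{-3k/4}\}$. Thus part (i) of Theorem \ref{main} holds if $k_0$ is large.

We look for solutions $\bv=\bar\bv+\bU+\bw$ with $\bw(t)\in\bV(\Omega)$. On $[t_k,t_{k-1}]$ we use the rescaled unknown
\begin{equation}\label{resc}
\bW(y,s):=L^{-k}\bw(L^{-k}y,L^{-2k}s),\qquad(y,s)\in\Omega_k\times[1,L^2],
\end{equation}
and denote by $\bz_k$ the same rescaling of $\bar\bv$. With $\bb_k:=\ba_k+\bz_k$, the problem becomes
\begin{equation}\label{stage}
\p_s\bW-\Delta\bW+\bb_k\cdot\nabla\bW+\bW\cdot\nabla\bb_k+\bW\cdot\nabla\bW+\nabla\pi=\bff_k,\qquad\bW(s)\in\bV(\Omega_k),
\end{equation}
where
$$\bff_k:=-\Big[\p_s\ba_k-\Delta\ba_k+\ba_k\cdot\nabla\ba_k-\nabla\big(\chi_k(\p_s\varphi+\tfrac12|\ba|^2)\big)\Big]-\bz_k\cdot\nabla\ba_k-\ba_k\cdot\nabla\bz_k.$$
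The square bracket vanishes for $|y|\le L^{k/4}$ and is $O((1+|y|)^{-N})$ for every $N$. Therefore
\begin{equation}\label{source}
|\bz_k|+|\nabla\bz_k|\le CL^{-k},\qquad\sup_s\|\bff_k(s)\|_{\bL^2(\Omega_k)}\le CL^{-k}=o(\eps_k),
\end{equation}
where the last relation uses $\rho<L$.

\subsection{The map between two consecutive scales}

Let $\mathcal B_k:=\{\bW_0\in\bV(\Omega_k):\ \|\bW_0\|\le3\eps_k,\ \|\nabla\bW_0\|\le1/2\}$.

\begin{lemma}\label{strong}
For large $k$ and $\bW_0\in\mathcal B_k$, problem \eqref{stage} with $\bW(1)=\bW_0$ has a unique strong solution on $[1,L^2]$. It depends continuously on $\bW_0$ in $\bV(\Omega_k)$, and, with norms taken over $\Omega_k$,
\begin{align}
&\sup_s\|\bW\|^2+\int_1^{L^2}\|\nabla\bW\|^2ds+\|\nabla\bW(L^2)\|^2\le C\eps_k^2,\label{s1}\\
&\sup_s\|\nabla\bW\|^2+\int_1^{L^2}\big(\|\nabla^2\bW\|^2+\|\p_s\bW\|^2\big)ds\le C\big(\|\nabla\bW_0\|^2+\eps_k^2\big).\label{s2}
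\end{align}
\end{lemma}

For the proof, see the Appendix. By \eqref{resc}, the initial value for the next time interval is
$$\mathcal N_k(\bW_0):=R_L\bW(L^2)\in\bV(\Omega_{k-1}).$$
We compare $\mathcal N_k$ with the half-space operator $K$. Extend $\Pi$ to $\bL^2(\R^3)$ by composing it with the orthogonal projection onto $\bH_+$. Since $\mathcal V_+$ is dense in $\bH_+$, there is a linear map $J_0:\mathcal E\to\mathcal V_+$ as close to the inclusion as we wish. Taking $J:=J_0(\Pi J_0)^{-1}$, we obtain $J:\mathcal E\to\mathcal V_+$ with
\begin{equation}\label{J}
\Pi J=I_{\mathcal E},\qquad\|J\|\le2,\qquad\|(I-J)K\Pi\|\le1.
\end{equation}
Note that $J\mathcal E\subset\bV(\Omega_k)$ for large $k$.

\begin{lemma}\label{hyper}
For large $k$ and all $\bW_0\in\mathcal B_k$,
\begin{equation}\label{hyp}
\|\Pi\mathcal N_k(\bW_0)-K\Pi\bW_0\|\le\eps_k,\qquad\|(I-J\Pi)\mathcal N_k(\bW_0)\|\le\eps_{k-1}.
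\end{equation}
\end{lemma}
\begin{proof}
Suppose that \eqref{hyp} fails along a sequence $k\to\infty$, and let $\by_k$ be the corresponding solutions of \eqref{stage} divided by $\eps_k$. By \eqref{s1}, they are bounded in $L^\infty(1,L^2;\bL^2(\R^3))\cap L^2(1,L^2;\bH^1(\R^3))$. They are solenoidal in $\R^3$ and vanish outside $\Omega_k$, so all weak limit points of $\by_k(s)$ belong to $\bH_+$.

Every $\bze\in\mathcal V_+$ is an admissible test function in \eqref{stage} for large $k$, and the functions $(\by_k(s),\bze)$ are uniformly Lipschitz. Along a subsequence we therefore have $\by_k(s)\wto\by(s)$ for every $s$, where $\by\in L^\infty(1,L^2;\bH_+)\cap L^2(1,L^2;\bV_+)$. In the equation for $\by_k$ the quadratic term carries the factor $\eps_k$. By \eqref{source} and \eqref{potid}, $\by$ solves \eqref{lin} with drift $\ba$. In particular, $R_L\by(L^2)=K\by(1)$ and $\|\by(1)\|\le3$.

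By \eqref{source}, the energy identity for $\by_k$ reads
$$\|\by_k(L^2)\|^2+2\int_1^{L^2}\|\nabla\by_k\|^2ds=\|\by_k(1)\|^2-2\int_1^{L^2}(\by_k\cdot\nabla\ba_k,\by_k)\,ds+o(1).$$
By Lemma \ref{compact}, the last integral converges to $\int(\by\cdot\nabla\ba,\by)\,ds$. Weak lower semicontinuity and the identity \eqref{energy} for $\by$ now give
$$\limsup\|\by_k(L^2)-\by(L^2)\|^2=\limsup\|\by_k(L^2)\|^2-\|\by(L^2)\|^2\le9-\|\by(1)\|^2.$$
Consequently,
$$\eps_k^{-1}\mathcal N_k(\eps_k\by_k(1))=K\by(1)+\mathbf r_k,\qquad\mathbf r_k\wto\bo,\qquad\limsup\|\mathbf r_k\|\le3.$$
As $\Pi$ has finite rank, $\Pi\mathbf r_k\to\bo$ and $\Pi\by_k(1)\to\Pi\by(1)$. So the first inequality in \eqref{hyp} holds for large $k$ in the subsequence. Next, $(I-J\Pi)K=K(I-\Pi)+(I-J)K\Pi$ on $\bH_+$. By \eqref{J} and \eqref{split},
$$\limsup\|(I-J\Pi)(K\by(1)+\mathbf r_k)\|\le3\big(\|K(I-\Pi)\|+1\big)+3<\rho.$$
Since $\rho\eps_k=\eps_{k-1}$, the second inequality holds as well, a contradiction.
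\end{proof}

\subsection{Proof of Theorem \ref{main}}

As in \cite{HWY,HQSZ}, the solutions are labelled by a coordinate prescribed at a positive time. To attain it we use a fixed point argument of the kind used for covering relations in dynamics \cite{ZG}. Take $k_0$ so large that $t_{k_0}<T$ and that all preceding statements apply for $k\ge k_0$. Fix any $\bet_*\in\mathcal E$ with $\|\bet_*\|\le\eps_{k_0}$. The further lower bounds imposed on $k_0$ below do not depend on $\bet_*$.

\textit{Step 1. Solutions starting at time $t_n$}. Let $n>k_0$, and consider the compact convex set
$$\mathcal C:=\{(\bet_k)_{k_0<k\le n}:\ \bet_k\in\mathcal E,\ \|\bet_k\|\le\eps_k\}.$$
Given a point of $\mathcal C$, put $\bet_{k_0}:=\bet_*$ and define recursively
\begin{equation}\label{rec}
\bW_n:=J\bet_n,\qquad\bW_{k-1}:=J\bet_{k-1}+(I-J\Pi)\mathcal N_k(\bW_k),\qquad k=n,\dots,k_0+1.
\end{equation}
By \eqref{J}, \eqref{hyp} and \eqref{s1}, an induction shows that
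\begin{equation}\label{recb}
\Pi\bW_k=\bet_k,\qquad\|\bW_k\|\le3\eps_k,\qquad\|\nabla\bW_k\|\le C\eps_k.
\end{equation}
The constant does not grow during the induction, because \eqref{s1} is uniform on $\mathcal B_k$. For large $k_0$ we thus have $\bW_k\in\mathcal B_k$, and \eqref{rec} makes sense. Now set
$$\bet_k':=(K|_{\mathcal E})^{-1}\big(\bet_{k-1}-\Pi\mathcal N_k(\bW_k)+K\bet_k\big),\qquad k_0<k\le n.$$
By \eqref{split} and \eqref{hyp}, $\|\bet_k'\|\le(\rho\eps_k+\eps_k)/(2\rho)\le\eps_k$. Hence $(\bet_k)\mapsto(\bet_k')$ is a continuous map of $\mathcal C$ into itself, and Brouwer's theorem provides a fixed point. At this point $\Pi\mathcal N_k(\bW_k)=\bet_{k-1}$, so \eqref{rec} reduces to
$$\bW_{k-1}=\mathcal N_k(\bW_k),\qquad k_0<k\le n.$$

Undoing the scaling \eqref{resc}, we obtain a field $\bw^{(n)}$ such that $\bar\bv+\bU+\bw^{(n)}$ is a strong solution of \eqref{1}--\eqref{3} on $[t_n,t_{k_0}]$. By \eqref{s2} and \eqref{recb}, for $k_0<k\le n$,
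\begin{equation}\label{phys}
\sup_{[t_k,t_{k-1}]}\|\nabla\bw^{(n)}\|^2+\int_{t_k}^{t_{k-1}}\big(\|\bw^{(n)}\|_{\bH^2(\Omega)}^2+\|\p_t\bw^{(n)}\|^2\big)dt\le CL^k\eps_k^2=C\kappa^k,
\end{equation}
where $\kappa:=L/\rho^2<1$. Moreover,
\begin{equation}\label{label}
\Pi R_{L^{-k_0}}\bw^{(n)}(t_{k_0})=\bet_*.
\end{equation}

\textit{Step 2. The limit $n\to\infty$}. By the Aubin--Lions lemma and a diagonal argument, a subsequence of $\bw^{(n)}$ converges in $C([t_k,t_{k_0}];\bH(\Omega))\cap L^2(t_k,t_{k_0};\bV(\Omega))$ for every $k$. The limit $\bw$ satisfies \eqref{label} and, for all $k>k_0$, \eqref{phys}. The field $\bar\bv+\bU+\bw$ is a strong solution of \eqref{1}--\eqref{3} on $(0,t_{k_0}]$. Since $\kappa<1$, we have $\bw(t)\to\bo$ in $\bV(\Omega)$ as $t\to0$, and
$$\|\bw\|^2_{C([0,t_{k_0}];\bV(\Omega))}+\|\bw\|^2_{L^2(0,t_{k_0};\bH^2(\Omega))}+\|\p_t\bw\|^2_{L^2(0,t_{k_0};\bH(\Omega))}\le C\kappa^{k_0}.$$

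\textit{Step 3. Continuation and conclusion}. For $t\ge t_{k_0}$ we have $\bU=\bo$, and $\bw$ has to solve the equation for perturbations of the smooth flow $\bar\bv$. If $A_\Omega$ is the Stokes operator of $\Omega$, the local strong solution satisfies
$$\frac{d}{dt}\|\nabla\bw\|^2+\|A_\Omega\bw\|^2\le C\big(\|\nabla\bw\|^2+\|\nabla\bw\|^6\big),$$
with $C$ depending only on $\Omega$ and $\bar\bv$. For large $k_0$ it therefore exists up to time $T$, and $\bw$ obeys the bound stated in (ii).

Put $\bv:=\bar\bv+\bU+\bw$. Since $\bar\bv+\bU$ is smooth for $t>0$, the regularity theory of strong solutions (see \cite{Hey,So}) shows that $\bv$ is smooth on $\overline\Omega\times(0,T]$. From \eqref{Ubound} we get, with norms over $\Omega$,
\begin{equation}\label{Unorms}
\|\bU(t)\|\le Ct^{1/4},\qquad\|\bU(t)\|_{\bL^3}\le C,\qquad\|\nabla\bU(t)\|+\|\p_t\bU(t)\|_{\bL^{6/5}}\le Ct^{-1/4}.
\end{equation}
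Thus $\bar\bv+\bU\in\mathcal X$ is a lifting of $\bh$, $\bv\in\mathcal X$ and $\bv(0)=\bv_0$. By Remark \ref{equality}, $\bv$ is a Leray--Hopf solution and satisfies the energy equality.

The datum $\bh$ does not depend on $\bet_*$. By \eqref{label}, different values of $\bet_*$ give different solutions. Since $\mathcal E\ne\{\bo\}$, there is a continuum of them. \qed

\begin{corollary}[Small boundary controls]\label{small}
Assume (A1). Let $\Gamma_0\subset\Gamma$ be open and non-empty, let $\eps>0$, and let $s,q\in[1,\infty]$ satisfy $1/s+1/q>1/2$. There is a boundary datum $\bh$, equal to $\bar\bh$ outside $\Gamma_0\times(0,\eps)$, such that
$$\|\bh-\bar\bh\|_{L^s(0,T;\bL^q(\Gamma))}+\|\bh-\bar\bh\|_{L^2(0,T;\bH^{1/2}(\Gamma))}\le\eps$$
and problem \eqref{1}--\eqref{4} has a continuum of Leray--Hopf solutions.
\end{corollary}
\begin{proof}
Apply Theorem \ref{main} with $x_0\in\Gamma_0$. By \eqref{Ubound} and \eqref{Unorms}, $\|\bU(t)\|_{\bL^q(\Gamma)}\le Ct^{1/q-1/2}$ and $\|\bU(t)\|_{\bH^{1/2}(\Gamma)}\le Ct^{-1/4}$, with $C$ independent of $\delta$. Since $\bU=\bo$ for $t\ge\delta$, both norms tend to zero with $\delta$.
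\end{proof}

\begin{remark}
(1) Corollary \ref{small} covers $\bL^p(\Sigma)$ for every $p<4$. In these spaces, the control-to-state map defined by Leray--Hopf solutions is not single-valued in any neighbourhood of a control that produces a smooth flow.

(2) The range of exponents reaches the border of the known well-posedness theory. If $1/s+1/q=1/2$ and $2<s<\infty$, then $\bL^q(\Gamma)\subset\mathbf W^{-1/r,r}(\Gamma)$ with $r=3q/2$ and $2/s+3/r=1$. This is the setting in which \cite{FGS} provides a unique local very weak solution in Serrin's class $L^s_t\bL^r_x$.

(3) The solutions of Theorem \ref{main} belong to $L^\infty(0,T;\bL^3(\Omega))$, which is a uniqueness class for Leray--Hopf solutions when $\bh=\bo$ (see \cite{KS}). They separate immediately: two of them that agreed at some time in $(0,t_{k_0}]$ would agree at $t_{k_0}$, by the uniqueness of strong solutions.
\end{remark}

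\section{Appendix}

\subsection{Proof of Lemma \ref{wp}}

Since $\|\curl\bw\times\bb\|\le C\|\nabla\bw\|$, existence, uniqueness and \eqref{energy} follow from the variational theory of linear parabolic equations. The regularity for $\bw(0)\in\bV_+$ is the maximal $L^2$ regularity of $A$.

To prove (i), we use
$$|(\curl\bw\times\bb,\bze)|\le C\|\bb\|_{\bL^6}\|\nabla\bw\|\,\|\bze\|^{1/2}\|\nabla\bze\|^{1/2}.$$
For $\bze=\bw$ the right-hand side is at most $\frac12\|\nabla\bw\|^2+C\|\bb\|_{\bL^6}^4\|\bw\|^2$. Put $|\bw|_*^2:=\sup_t\|\bw\|^2+\int_0^\tau\|\nabla\bw\|^2dt$. Gronwall's lemma gives $|\bw|_*\le C\|\bw(0)\|$. If $\bw'$ is the solution with drift $\bb'$ and the same initial value, then $\bw-\bw'$ solves \eqref{lin} with right-hand side $\curl\bw'\times(\bb'-\bb)$. The same estimates and H\"older's inequality in time yield
$$|\bw-\bw'|_*^2\le C\|\bb-\bb'\|_{L^4(0,\tau;\bL^6)}\,|\bw'|_*\,|\bw-\bw'|_*,$$
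which implies (i).

For (ii), let $\bw_n(0)\wto\bo$ in $\bH_+$, so that $\bw_n(t)\wto\bo$ for every $t$. By \eqref{weak}, $\bw_n(t)-e^{-tA}\bw_n(0)$ solves the Stokes system with zero initial value and source $\bze\mapsto(\bw_n,[\bb,\bze])$. The norm of this source in $\bV_+'$ is at most $C\|(1+|x|)^{-1}\bw_n\|$, which tends to zero in $L^2(0,\tau)$ by Lemma \ref{compact}. Hence $\bw_n(\tau)-e^{-\tau A}\bw_n(0)\to\bo$ in $\bH_+$. \qed

\subsection{Proof of Lemma \ref{strong}}

Let $A_k$ be the Stokes operator of $\Omega_k$. The inequalities
$$\|\nabla^2\bW\|\le C\|A_k\bW\|,\qquad\|\bW\cdot\nabla\bW\|\le\|\bW\|_{\bL^6}\|\nabla\bW\|_{\bL^3}\le C\|\nabla\bW\|^{3/2}\|A_k\bW\|^{1/2}$$
hold on $D(A_k)$ with constants independent of $k$, because they hold in $\Omega$ and are invariant under dilations. For fixed $k$, the local existence, uniqueness and continuous dependence of strong solutions are standard. It remains to prove uniform bounds.

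The fields $\bb_k$ are bounded in $\mathbf W^{1,\infty}(\Omega_k)$. Testing \eqref{stage} by $\bW$ and using \eqref{source} and Gronwall's lemma, we get
\begin{equation}\label{A1}
\sup_s\|\bW\|^2+\int\|\nabla\bW\|^2ds\le C\eps_k^2
\end{equation}
on the interval of existence. Testing by $A_k\bW$ gives
\begin{equation}\label{A2}
\frac{d}{ds}\|\nabla\bW\|^2+\|A_k\bW\|^2\le C\big(\|\nabla\bW\|^6+\|\nabla\bW\|^2+\|\bW\|^2+\|\bff_k\|^2\big).
\end{equation}
As long as $\|\nabla\bW\|\le1$, the time integral of the right-hand side is at most $C\eps_k^2$ by \eqref{A1}. Then $\|\nabla\bW\|^2\le\frac14+C\eps_k^2<1$ for large $k$. So the solution exists on $[1,L^2]$, and \eqref{s2} follows from \eqref{A2} and the equation. Finally, multiplying \eqref{A2} by $s-1$, integrating and using \eqref{A1}, we obtain $\|\nabla\bW(L^2)\|^2\le C\eps_k^2$. This proves \eqref{s1}. \qed

\end{document}
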